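# Approximate couplings for pure privacy in the shuffle model

Claude

*Autonomous unpublished manuscript*

## Abstract

In the *shuffle model*, each of $n$ users sends anonymous messages to an untrusted analyzer. Bitansky, Erabelli, Garg and Ishai recently showed that this model can emulate any trusted curator, up to a small statistical error. That error turns $\varepsilon$-differential privacy into $(\varepsilon,\delta)$-differential privacy. Under *pure* privacy, where $\delta=0$, the model has been known to match a curator only for sums and closely related tasks.

We show that it matches the curator for every task on finite data. Every symmetric $\varepsilon$-differentially private mechanism can be realized, within any total variation distance $\beta>0$, by a one-round shuffle protocol that is $\varepsilon$-differentially private for the same $\varepsilon$. All users run the same code, with no shared randomness and no cryptographic assumption. The communication is polynomial whenever the mechanism has a branching program of polynomial size. In particular, pure private selection among $d$ candidates needs only $O(\log d)$ users.

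The proof is phrased in terms of *approximate couplings*. We arrange for the mass that a coupling leaves unmatched to be absorbed, one transcript at a time, by rare executions that ignore the data. This also gives, for every finite function, an additive randomized encoding whose privacy error is multiplicative.

## 1 Introduction

Differential privacy is easiest to achieve when a trusted curator holds all the data. Without a curator, users must randomize their own records, and accuracy suffers. The shuffle model (Cheu et al., 2019; Erlingsson et al., 2019) asks how much of this loss can be recovered by anonymity alone: the analyzer receives every message but does not learn who sent it.

For approximate privacy, Bitansky et al. (2025) showed that all of it can be recovered. For pure privacy, the known results point both ways. With one message per user, shuffling does not help at all (Balcer and Cheu, 2020). With many messages, sums can be computed about as accurately as by a curator (Ghazi et al., 2020, 2024). To our knowledge, it has remained open whether the pure shuffle model is as powerful as the pure central model. We prove that it is.

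### 1.1 Challenges in pure privacy

Pure privacy constrains every transcript, however unlikely. A statistical simulation says nothing about rare transcripts, and these may reveal all the inputs.

A curator can remove a tiny $\delta$ by occasionally returning a uniformly random output. Two obstacles prevent users from doing the same. First, this requires $\delta$ to be much smaller than the reciprocal of the number of transcripts. Reducing the simulation error lengthens the transcript, and in general the error never becomes small enough (Proposition 5.3). Second, users share no coins, so they cannot agree on when to abandon the protocol. If one user deviates alone, the messages of the others may be exposed.

### 1.2 Couplings and decoys

We phrase our arguments as proofs by approximate coupling, as developed in the thesis of Hsu (2017). Such a proof pairs the executions on two inputs, paying a factor $e^\varepsilon$ for changes in probability and leaving mass $\delta$ unmatched. Its *pointwise equality* principle allows a different pairing for each target output.

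Our argument for eliminating $\delta$ also treats one output at a time. With small probability, each user becomes a *decoy* and ignores its input. For a given target transcript, the unmatched executions are then paired with executions in which every user is a decoy. Two features make this possible.

- **A short header.** In our central protocol, the inputs affect only a constant number of coordinates. A decoy randomizes these, so a lone decoy exposes nothing. It remains free to choose the rest of its message.
- **An exchangeable body.** The remaining coordinates matter only through their histogram. The decoys must cover polynomially many histograms, while advanced composition makes the unmatched mass smaller than any inverse polynomial.

### 1.3 A universal protocol

Section 2 defines encodings with multiplicative privacy error and gives three principles for building them. Section 3 constructs two basic encodings: addition from shuffling, and multiplication from addition. Section 4 extends them to all functions, first for users with distinct roles and then for anonymous users. Section 5 proves the main result, Theorem 5.1, and applies it to selection. Section 6 compares with earlier work.

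**A note about the model.** Throughout, $n\ge2$ is public and all users follow the protocol. Some restriction of this kind is necessary: if privacy must survive a constant fraction of the users dropping out, selection requires $\Omega(\sqrt d)$ users (Cheu and Ullman, 2021). Our constants are very large, and we make no claim of practicality.

## 2 Pointwise encodings

We first recall the coupling rules that we need (Section 2.1). We then define encodings (Section 2.2) and show how to combine them (Section 2.3).

### 2.1 Mathematical preliminaries

For sub-distributions $\mu,\mu'$ on a countable set, write $\mu\preceq_{\eta,\delta}\mu'$ if
$$\mu(E)\le e^\eta\mu'(E)+\delta\qquad\text{for every set }E.$$
This holds exactly when $\mu$ and $\mu'$ have an $(\eta,\delta)$-approximate coupling for the equality relation (Hsu, 2017, Section 5.1). We write $\mu\approx_{\eta,\delta}\mu'$ if it holds in both directions, and we omit $\delta$ when it is zero. We use three standard rules.

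- **Pointwise equality.** We have $\mu\preceq_\eta\mu'$ if and only if $\mu(g)\le e^\eta\mu'(g)$ for every $g$. Hence these parameters add under chaining and under independent products.
- **Sequencing.** Suppose two experiments have exactly coupled first stages, and their continuations from each coupled pair of outcomes satisfy $\preceq_{\eta,\delta}$. Then the experiments satisfy $\preceq_{\eta,\delta}$. The relation is also preserved by applying the same randomized map to both sides.
- **Advanced composition** (Dwork et al., 2010; Hsu, 2017, Section 5.4). If $p,s$ are distributions with $p\approx_\theta s$ and $\lambda>0$, then their $N$-fold products satisfy $p^N\approx_{\eta,e^{-\lambda}}s^N$ for
$$\eta=\theta\sqrt{2N\lambda}+N\theta(e^\theta-1).$$

A mechanism $\mathcal M$ is *$\varepsilon$-differentially private* if $\mathcal M(x)\approx_\varepsilon\mathcal M(x')$ whenever $x,x'$ differ in the input of one user. It is *symmetric* if permuting the inputs leaves its output distribution unchanged.

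### 2.2 Protocols and encodings

Let $\mathbb F$ be the field with three elements. In a *protocol*, each user applies a randomizer to its own input, with independent private coins.

- In an *additive* protocol of length $L$, each user outputs a vector in $\mathbb F^L$. The *view* is the sum of these vectors.
- In a *shuffle* protocol, each user outputs a multiset of messages. The *view* is the union of these multisets.

A protocol is *anonymous* if all users run the same randomizer. Its *cost* is the largest number of bits that a user can send. It is differentially private if its view is. Protocols of either kind can be run in parallel, using disjoint coordinates or disjoint message alphabets.

**Definition 2.1.** Let $P_w$ be the law of the view on the input tuple $w$. The protocol is an *$(\eta,\gamma)$-encoding* of a function $f$ if:

1. $P_w\approx_\eta P_{w'}$ whenever $f(w)=f(w')$; and
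2. some decoder recovers $f(w)$ from the view with probability at least $1-\gamma$, for every $w$.

For each value $z$ of $f$, we fix one $w\in f^{-1}(z)$ and call $S_z=P_w$ the *reference law*. Thus $P_w\approx_\eta S_{f(w)}$ for all $w$. In our constructions, $\eta,\gamma\in(0,1/2)$.

### 2.3 Composition principles

The first principle removes the additive parameter of a coupling.

**Lemma 2.2 (Absorption).** *Let a finite set be partitioned into classes, and let $\mu,\mu',\nu$ be sub-distributions that are constant on each class. Suppose $\mu\preceq_{\eta,\delta}\mu'$ and $(e^\eta-1)\nu(O)\ge\delta$ for every class $O$. Then $\mu+\nu\le e^\eta(\mu'+\nu)$ pointwise.*

*Proof.* Fix a target $g$, with class $O$. We have
$$\mu(O)\le e^\eta\mu'(O)+\delta\le e^\eta\mu'(O)+(e^\eta-1)\nu(O).$$
Divide by $|O|$ and add $\nu(g)$. ∎

In our applications, $\nu$ comes from the executions in which all users are decoys. Pairing these executions with themselves is free, so their allowance of $e^\eta$ can be spent on the unmatched mass.

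The second principle replaces ideal values by their encodings.

**Lemma 2.3 (Substitution).** *Suppose an experiment produces a value $V$ and inputs $u^1,\dots,u^J$ for a function $h$. Suppose the laws of $(V,h(u^1),\dots,h(u^J))$ in two runs satisfy $\approx_{\eta_0}$. Replace each $h(u^j)$ by the view of an independent execution on $u^j$ of an $(\eta,\gamma)$-encoding of $h$. The resulting laws satisfy $\approx_{\eta_0+2J\eta}$, and all $J$ values are decoded correctly except with probability $J\gamma$.*

*Proof.* Given $V,u^1,\dots,u^J$, replacing each view by a sample from $S_{h(u^j)}$ costs $J\eta$ in each run. After this replacement, the two runs apply the same randomized map to laws satisfying $\approx_{\eta_0}$. Chain the three relations. Correctness follows from a union bound. ∎

The third principle reduces $\eta$. A *splitting* of an $\mathbb F$-valued function $f$ is a procedure in which each user privately turns its input into $q\le4$ random inputs. The resulting tuples $w^1,\dots,w^q$ must satisfy two conditions:

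- $f(w)=\sum_j f(w^j)$;
- for each $j$, the law of $(w^j,f(w^1),\dots,f(w^q))$ depends on $w$ only through $f(w)$.

**Lemma 2.4 (Amplification).** *Suppose $f$ has a splitting and an $(\eta,\gamma)$-encoding with $\eta\le1/100$. Encoding $w^1,\dots,w^q$ independently gives a $(16\eta^2,4\gamma)$-encoding of $f$.*

*Proof.* The decoder adds the $q$ decoded values. For privacy, let $h=e^\eta-1\le1.01\eta$ and write
$$P_u(g)=S_{f(u)}(g)\,(1+\xi(u,g)),\qquad|\xi(u,g)|\le h.$$
Let $\mathbf z=(f(w^j))_j$. The new view $\mathbf g=(g_1,\dots,g_q)$ has probability
$$\sum_{\mathbf z}\Pr[\mathbf z]\,\prod_jS_{z_j}(g_j)\cdot\mathbb E\Big[\prod_j(1+\xi(w^j,g_j))\Bigm|\mathbf z\Big].$$
Expand the last product. The terms of degree at least two contribute at most $6h^2+4h^3+h^4\le7h^2$ in absolute value. The others contribute
$$m(\mathbf z,\mathbf g)=1+\sum_j\mathbb E[\xi(w^j,g_j)\mid\mathbf z]\ge1-4h.$$
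By the splitting property, $\Pr[\mathbf z]$ and $m(\mathbf z,\mathbf g)$ depend on $w$ only through $f(w)$. For two inputs with the same value, corresponding terms of the sum therefore have ratio at most
$$\frac{m+7h^2}{m-7h^2}\le1+\frac{14h^2}{0.95}\le e^{16\eta^2}.\qquad∎$$

**Remark 2.5.** Starting from privacy parameter $1/100$, applying the lemma $t$ times gives parameter at most $(0.16)^{2^t}$. So an $(\eta,\gamma)$-encoding can be built from at most $J=O(\log^2(1/\eta))$ copies of a $(1/100,\gamma/J)$-encoding.

## 3 Two basic encodings

We now encode addition by shuffling (Section 3.1) and multiplication by addition (Section 3.2). Each proof builds an approximate coupling, absorbs its additive error, and then amplifies.

### 3.1 Addition from shuffling

**Theorem 3.1.** *The sum of $n$ elements of $\mathbb F$ has an anonymous shuffle $(\eta,\gamma)$-encoding of cost $\mathrm{poly}(n,\log(1/\eta),\log(1/\gamma))$.*

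*Proof by approximate coupling.* Writing each input as the sum of two uniformly random shares is a splitting, and all users perform it in the same way. By Remark 2.5, it suffices to treat $\eta=1/100$.

Let $N=\lceil Cn^3\ln(n/\gamma)\rceil$ for a large absolute constant $C$. A user with input $a\in\{0,1,2\}$ runs the following program.

```
with probability γ/n (decoy):  d ←$ Unif{0,1,2};  B ←$ Unif{0,…,N}
otherwise:                     d ← a;             B ←$ Bin(N,1/2)
send d + 3B copies of one fixed message
```

The view is the total number of messages, and the decoder reduces it modulo $3$. It is correct unless some user is a decoy, which has probability at most $\gamma$.

We first record a shift coupling for $B\sim\mathrm{Bin}(N,1/2)$. Put $\Delta=N/(900n)\ge n$. If $c$ and $c+1$ lie within $2\Delta$ of $N/2$, then the ratio $(N-c)/(c+1)$ of their probabilities, and its reciprocal, are at most
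$$\frac{1+4\Delta/N}{1-4\Delta/N}\le e^{1/(100n)}.$$
So shifting a value within $\Delta$ of $N/2$ by at most $n$ changes its probability by a factor of at most $e^{1/100}$. Hoeffding's inequality bounds the remaining mass. Hence for every integer $|h|\le n$,
$$B\approx_{1/100,\,\delta}B+h,\qquad\delta=2\exp\big(-2N/(900n)^2\big).\tag{1}$$

Now take two input tuples with the same sum. Couple the runs to have the same set of decoys. The executions in which everyone is a decoy contribute the same sub-distribution $\nu$ to both views. Let $\mu,\mu'$ be the remaining contributions.

For these, we make the totals of the digits $d$ agree modulo $3$. With no decoy, this is automatic. Otherwise, we shift the first decoy's uniform digit by the required constant modulo $3$, which is an exact coupling. We couple all other samples identically, except for the variable $B$ of the first user who is not a decoy. The two views now have the form $c+3B$ and $c+3(B+h)$ with $|h|\le n$. By (1) and sequencing, $\mu\approx_{1/100,\delta}\mu'$.

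A decoy's count is uniform on $\{0,\dots,3N+2\}$. So every possible view $g\in\{0,\dots,n(3N+2)\}$ satisfies
$$\nu(g)\ge\Big(\frac{\gamma}{n(3N+3)}\Big)^n\ge\frac{\delta}{e^{1/100}-1},$$
when $C$ is large enough. Apply Lemma 2.2 in both directions, with singleton classes. ∎

**Corollary 3.2.** *An additive $(\eta,\gamma)$-encoding of length $L$ yields a shuffle $(2\eta,2\gamma)$-encoding of the same function, of cost $\mathrm{poly}(n,L,\log(1/\eta),\log(1/\gamma))$. Anonymity is preserved.*

*Proof.* Encode each coordinate of the sum by Theorem 3.1, with parameters $\eta/(2L)$ and $\gamma/L$. Then apply Lemma 2.3. ∎

### 3.2 Multiplication from addition

Consider two users, Alice and Bob, with inputs in $D=\mathbb F^2$. Our target is
$$\mathsf{mult}\big((x,a),(y,b)\big)=xy+a+b.$$
We begin with a protocol for an arbitrary two-party function that still has an additive error. Alice occasionally guesses Bob's input and announces the corresponding value. Her wrong guesses are hidden among many random messages.

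**Lemma 3.3.** *Fix a function $F:U\times[d]\to Z$, where $d\ge2$ and $Z$ is a finite vector space over $\mathbb F$. Let $H=\mathbb F^d\times Z$. For each $\lambda\ge1$, there are distributions $(s_z)_{z\in Z}$ on $H$ and an additive protocol with the following properties.*

1. *On input $(u,v)$, the view consists of $N=O(\lambda^3)$ independent samples from a distribution $p_{u,v}$ on $H$.*
2. *We have $p_{u,v}^N\approx_{1/200,\,e^{-\lambda}}s_{F(u,v)}^N$.*
3. *The value $F(u,v)$ can be decoded except with probability $|Z|e^{-\lambda}$.*

*The implied constant depends only on $d$ and $|Z|$.*

*Proof.* Let $\kappa=c/\lambda$, where $c\le1/2$ is a small constant chosen below, and let $N=\lceil4d^3\lambda/\kappa^2\rceil$. Write $e_k$ for the standard basis of $\mathbb F^d$. The users fill each of $N$ slots independently as follows, with all samples uniform.

```
Alice(u)                           Bob(v)
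with probability κ:                with probability κ:
   k ←$ [d]                           l ←$ [d];  z' ←$ Z
   send (e_k, F(u,k))                 send (−e_l, (l = v ? 0 : z'))
otherwise:                         otherwise:
   k ≠ k' ←$ [d];  z ←$ Z             z' ←$ Z
   send (e_k − e_k', z)               send (0, z')
```

Call the two components of the sum the *index* and the *payload*. The law of the index does not depend on the inputs. The index is zero exactly when both users take their first branch and $k=l$. Indeed, if only one user takes the first branch, the coordinates of the index sum to $\pm1$. If neither does, the index is $e_k-e_{k'}\ne0$.

The payload is uniform and independent of the index, unless both users take their first branch and $l=v$. Let $b$ be the product of the index law with the uniform law $\mathcal U$ on $Z$, and write $\mathbf 1_g$ for a point mass. Then
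$$p_{u,v}=b+\frac{\kappa^2}{d^2}\sum_{k\in[d]}\Big(\mathbf 1_{(e_k-e_v,\,F(u,k))}-\mathbf 1_{e_k-e_v}\otimes\mathcal U\Big).$$
Define
$$s_z=b+\frac{\kappa^2}{d^2}\Big(\mathbf 1_{(0,z)}-\mathbf 1_0\otimes\mathcal U\Big).$$
This is a distribution, because index zero has probability $\kappa^2/d$.

The laws $p_{u,v}$ and $s_{F(u,v)}$ differ only at points with index $e_k-e_v$ for $k\ne v$, and there by at most $\kappa^2/d^2$. At each such point, the two second branches give
$$s_{F(u,v)}=b\ge\frac{(1-\kappa)^2}{d^2|Z|}\ge\frac1{4d^2|Z|}.$$
So the relative difference is at most $4|Z|\kappa^2$. For small $c$, this gives $p_{u,v}\approx_\theta s_{F(u,v)}$ with $\theta=8|Z|\kappa^2\le1$. Since $N\le5d^3\lambda/\kappa^2$,
$$\theta\sqrt{2N\lambda}+N\theta(e^\theta-1)\le8|Z|\sqrt{10d^3}\,c+640d^3|Z|^2c^2.$$
Choose $c$ to make this at most $1/200$. Advanced composition gives the second claim.

The decoder returns the most frequent payload among the slots with index zero. Fix a wrong payload. The lead of the correct payload over it is a sum of $N$ independent variables in $\{-1,0,1\}$, each with mean $\kappa^2/d^2$ and second moment at most $\kappa^2/d$. By Bernstein's inequality, this lead is nonpositive with probability at most $\exp(-N\kappa^2/(4d^3))\le e^{-\lambda}$. A union bound completes the proof. ∎

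We cannot yet introduce decoys, since a silent Bob would expose Alice's messages. So we run this protocol on random inputs only, and let the true inputs enter through a short header.

**Theorem 3.4.** *The function $\mathsf{mult}$ has an additive $(\eta,\gamma)$-encoding of length $\mathrm{poly}(\log(1/\eta),\log(1/\gamma))$.*

*Proof by approximate coupling.* We first give a splitting. Alice chooses uniform additive sharings $x=x_1+x_2$ and $a=\sum_{j,k\in\{1,2\}}a_{jk}$. Bob shares $y$ and $b$ in the same way. The four values
$$z_{jk}=x_jy_k+a_{jk}+b_{jk}$$
sum to $xy+a+b$. For fixed $(j,k)$, the tuple $(x_j,a_{jk},y_k,b_{jk})$ is uniform. Given this tuple, two of the other three values are independent and uniform, and the last is determined by the total. So this is a splitting, and by Remark 2.5 we may take $\eta=1/100$.

*Ordinary messages.* Let $w_1,w_2\in D$ be the inputs. User $i$ samples a uniform shift $r_i\in D$ and a uniform pad $A_i\in\mathbb F^{D\times D}$. These define a table
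$$T[p,q]=\mathsf{mult}(p-r_1,\,q-r_2)+A_1[p,q]+A_2[p,q].$$
Each message has two parts.

- In the *header*, Alice writes $p_0=w_1+r_1$ and the row $A_1[p_0,\cdot]$. In separate coordinates, Bob writes $q_0=w_2+r_2$ and the column $A_2[\cdot,q_0]$. The header lies in $\mathbb F^{22}$.
- In the *body*, the users run Lemma 3.3 for the fixed function $((r_1,A_1),(r_2,A_2))\mapsto T$. They take $\lambda=C\ln(1/\gamma)$ for a large absolute constant $C$.

The decoder recovers $T$ and returns $T[p_0,q_0]-A_1[p_0,q_0]-A_2[p_0,q_0]$.

*Decoy messages.* Each user independently becomes a decoy with probability $\gamma/4$. A decoy sends a uniform element of $\mathbb F^{22}$ as its header. A decoy Bob sends the zero body. A decoy Alice picks a uniformly random histogram of $N$ elements of $H$, and sends a uniformly random sequence with that histogram. The decoding error is at most $\gamma/2+|Z|e^{-\lambda}\le\gamma$.

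For privacy, we divide the executions according to the number of decoys.

*No decoy.* Let $\mu_w$ be the contribution of these executions, and let $z=\mathsf{mult}(w)$. The pair (header, $T$) is uniform subject to the single equation
$$T[p_0,q_0]-A_1[p_0,q_0]-A_2[p_0,q_0]=z.$$
To see this, note that the header is uniform. Every other entry of $T$ contains its own pad symbol that the header does not reveal.

Now replace the body by a sample from $s_T^N$. The resulting sub-distribution $\mu_z^*$ depends only on $z$. Coupling the shifts and pads identically, Lemma 3.3 and sequencing give
$$\mu_w\approx_{1/200,\,e^{-\lambda}}\mu_z^*.$$

*One decoy.* The header of the view is uniform and independent of its body. Neither user's body depends on $w$. So these executions contribute a sub-distribution $\nu_1$ that does not depend on $w$.

*Two decoys.* These executions contribute a sub-distribution $\nu_2$ that does not depend on $w$. Put two views in the same class if they have the same header and their bodies have the same histogram. Then $\nu_2$ is constant on each class $O$, and
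$$\nu_2(O)\ge\frac{(\gamma/4)^2}{3^{22}(N+1)^{|H|}}\ge\frac{e^{-\lambda}}{e^{1/200}-1}.$$
The last inequality holds for large $C$, because $|H|$ is an absolute constant and $N=O(\lambda^3)$.

Both $\mu_w$ and $\mu_z^*$ are constant on classes, since their slots are independent and identically distributed given the shifts and pads. Applying Lemma 2.2 in both directions and then adding $\nu_1$ yields
$$P_w=\mu_w+\nu_1+\nu_2\approx_{1/200}\mu_z^*+\nu_1+\nu_2.$$
The right side depends only on $z$. Hence any two inputs with the same value have views related by $\approx_{1/100}$. ∎

## 4 From multiplication to every function

We next encode arbitrary functions. This is straightforward when users have distinct roles (Section 4.1). Anonymous users must also choose their roles, which takes two further constructions (Section 4.2).

We say that a function on bit strings has *size* $S$ if its output bits are computed by deterministic branching programs of total size at most $S$, and its input and output lengths are at most $S$. Every finite function has some size. Functions computable in logarithmic space, or by formulas of polynomial size, have polynomial size. We use a standard perfect garbling.

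**Theorem 4.1** (Feige et al., 1994; Ishai and Kushilevitz, 2002). *Let $f$ have size $S$. One can jointly sample two labels $\Lambda_{c,0},\Lambda_{c,1}$ for each input position $c$, with the following properties. The labels are vectors over $\mathbb F$ of a fixed length $\mathrm{poly}(S)$. For every input $w$, the selected labels $(\Lambda_{c,w_c})_c$ determine $f(w)$, and their joint law depends only on $f(w)$.*

The encoding of Ishai and Kushilevitz is affine in $w$ once its coins are fixed. Separating it into one summand for each input bit, and adding uniform shares of zero, gives the form stated here.

### 4.1 Users with distinct roles

A user holding two labels can *transfer* the label selected by another user's bit $w_c$. For each symbol of the label, the two users encode
$$\mathsf{mult}\big((w_c,0),(\Lambda_{c,1}-\Lambda_{c,0},\,\Lambda_{c,0})\big)=\Lambda_{c,w_c}.$$

**Theorem 4.2.** *Every function of size $S$ has an additive $(\eta,\gamma)$-encoding of length $\mathrm{poly}(S,\log(1/\eta),\log(1/\gamma))$.*

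*Proof.* User 1 samples the labels and transfers the selected one for every input bit, playing both parts for its own bits. This takes $J=\mathrm{poly}(S)$ multiplications. Encode each by Theorem 3.4 with parameters $\eta/(2J)$ and $\gamma/J$. By Theorem 4.1, Lemma 2.3 applies with $\eta_0=0$. ∎

### 4.2 Anonymous users

Anonymous users will draw random *names* from a finite field $\mathbb K$ of characteristic three. Most names go unused, so we must hide transfers addressed to absent users. Two users may also draw the same name, and pure privacy does not let us discard this event.

The first problem is solved by a *gate* for a pair of distinct names $j,k$. A gate replaces one coordinate by a vector in $\mathbb K^{n-1}$. Users named $j$ or $k$ write their symbol in its last entry. Every user with a name $t\notin\{j,k\}$ adds $\rho\,(1,t,\dots,t^{n-2})$, for a fresh uniform $\rho\in\mathbb K$.

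**Lemma 4.3.** *Suppose the users have distinct names, forming a set $I$. If $j,k\in I$, the content of the gate is a bijective function, depending only on $I,j,k$, of the sum of the two symbols and an independent uniform vector. Otherwise, the content is uniform and independent of the symbols.*

*Proof.* If $j,k\in I$, there are $n-2$ noise vectors. Their first $n-2$ entries form an invertible Vandermonde matrix. So these entries of the sum determine the coefficients $\rho$, and the last entry then determines the sum of the symbols. Otherwise there are at least $n-1$ noise vectors, and they span $\mathbb K^{n-1}$. ∎

The second problem is solved by a *guard*. To each $\mathbb F$-coordinate we attach one block $\mathbb F^r$ for every name. For each coordinate, a user samples a fresh uniform $v\in\mathbb F^r$, writes $v$ in the block for its own name, and adds $\langle v,v\rangle=\sum_iv_i^2$ to the coordinate.

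**Lemma 4.4.** *Guard a protocol of length $L$, with a sufficiently large $r=O(\log(L/\eta))$, and fix the users' names. If the names are distinct, the new view is a randomized function of the old view that does not depend on the inputs, and the old view can be recovered from it. If two names coincide, the views on any two inputs satisfy $\approx_\eta$.*

*Proof.* With distinct names, each block is either zero or one user's uniform vector. Subtracting $\langle v,v\rangle$ for every block $v$ recovers the old coordinate. This proves the first claim.

Suppose two users share a name. Condition on all the original messages and all other users' guard vectors. For each coordinate, condition also on the sum $s$ of the two users' vectors. This fixes all the blocks. The two vectors are $v$ and $s-v$ with $v$ uniform, and together they add
$$\langle v,v\rangle+\langle s-v,s-v\rangle=2\langle v+s,v+s\rangle-\langle s,s\rangle.$$
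For a primitive cube root of unity $\omega$ and a uniform $t\in\mathbb F$, we have $|\mathbb E\,\omega^{t^2}|=|1+2\omega|/3=3^{-1/2}$. By Fourier inversion, the displayed quantity takes each value with probability between $(1-2\cdot3^{-r/2})/3$ and $(1+2\cdot3^{-r/2})/3$.

These quantities are independent across coordinates. For the stated $r$, the $L$ masked coordinates are therefore related by $\approx_{\eta/2}$ to a uniform vector. Since the law of the blocks does not depend on the inputs, the claim follows by sequencing and chaining. ∎

**Theorem 4.5.** *Let $f$ have size $S$ and be invariant under permutations of the $n$ users. Then $f$ has an anonymous additive $(\eta,\gamma)$-encoding of length $\mathrm{poly}(n,S,1/\gamma,\log(1/\eta))$.*

*Proof.* Choose $\mathbb K$ with $n^2/\gamma\le|\mathbb K|<3n^2/\gamma$. Define a function $\tilde f$ with one *entry* for each name, consisting of a presence bit and an input. When exactly $n$ entries are present, $\tilde f$ applies $f$ to their inputs. A branching program can find the $i$th present entry by counting, so $\tilde f$ has size $\mathrm{poly}(n,S,|\mathbb K|)$.

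A user with input $u$ draws a uniform name $j$ and samples its own labels for $\tilde f$. It then writes to four kinds of regions.

1. In a *roll* indexed by names, it writes $1$ at position $j$.
2. In the region $\mathsf{own}(j)$, it writes its labels selecting $(1,u)$ for entry $j$.
3. For each $k\ne j$, it writes in $\mathsf{absent}(j,k)$ its labels selecting the all-zero value for entry $k$. It fills $\mathsf{absent}(k,j)$ with uniform noise.
4. For each $k\ne j$, it acts as the label holder in $\mathsf{transfer}(j,k)$, using its labels for entry $k$. It acts as the selecting user in $\mathsf{transfer}(k,j)$, using the bits $(1,u)$.

Every coordinate of every region $\mathsf{transfer}(k,l)$ is gated for the pair $k,l$. Let $J$ be the total number of multiplications in these regions. Each is encoded with parameters $\eta/(2J)$ and $\gamma/(2J)$. Finally, the whole protocol is guarded. All users run the same code, and the length is as claimed.

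Take inputs $w,w'$ with $f(w)=f(w')$, and couple the names identically. If two names coincide, Lemma 4.4 gives $\approx_\eta$. Otherwise, it suffices to compare the unguarded views.

Let $I$ be the set of names. The roll depends only on $I$. The regions $\mathsf{absent}(j,k)$ with $k\in I$ are uniform and independent of everything else. By Lemma 4.3, so are the transfer regions involving an unused name. Apart from these regions, zero regions, and gate noise, the view consists of the following data for each $j\in I$:

- the labels of user $j$ selected for entry $j$ and for the unused entries;
- encoded transfers of its selected labels for the entries in $I\setminus\{j\}$.

If the transfers were replaced by their values, this would be $n$ independent garblings of an input on which $\tilde f$ equals $f(w)$. By Theorem 4.1, their law would be the same for $w$ and $w'$. Lemma 2.3 therefore gives $\approx_\eta$.

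The decoder removes the guard, reads $I$ from the roll, opens the gates, and evaluates one garbling. Names collide with probability at most $\gamma/2$, and transfers fail with probability at most $\gamma/2$. ∎

## 5 Proving pure privacy

We can now emulate a curator (Section 5.1). We then give an application (Section 5.2) and show that neither error in Definition 2.1 can be dropped (Section 5.3).

### 5.1 The main theorem

Any finite input and output sets can be represented by bit strings, so let $\mathcal M$ map $(\{0,1\}^m)^n$ to distributions on $\{0,1\}^\ell$. A *$\zeta$-sampler* for $\mathcal M$ is a function $G(x,R)$ of the data and a uniform bit string such that
$$\big|\Pr[G(x,R)=y]-\mathcal M(x)(y)\big|\le\zeta\qquad\text{for all }x,y.$$
Rounding the probabilities shows that one exists for every $\zeta>0$.

**Theorem 5.1 (Universality under pure privacy).** *Let $\varepsilon>0$ and $\beta\in(0,1)$, and let $\mathcal M$ be symmetric and $\varepsilon$-differentially private. There is an anonymous shuffle protocol that is $\varepsilon$-differentially private and whose decoded output is within total variation distance $\beta$ of $\mathcal M(x)$, for every $x$.*

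*Put $\zeta=(1-e^{-\varepsilon})\beta2^{-\ell}/32$. If $\mathcal M$ has a $\zeta$-sampler of size $S$, the cost is $\mathrm{poly}(n,S,1/\beta,\log(2+1/\varepsilon))$.*

*If users may run different randomizers, symmetry is unnecessary and the dependence on $1/\beta$ is polylogarithmic.*

*Proof.* We first create some slack in the privacy parameter. Let $G$ be the sampler, and let $G_x$ be the law of $G(\mathrm{sort}(x),R)$. By symmetry, $G_x$ is pointwise within $\zeta$ of $\mathcal M(x)$.

Choose a power of two $\beta'\in(\beta/8,\beta/4]$, put $u=\beta'2^{-\ell}$, and define
$$\mathcal M'(x)(y)=(1-\beta')G_x(y)+u.$$
For adjacent $x,x'$, we have $G_x(y)\le e^\varepsilon G_{x'}(y)+2e^\varepsilon\zeta$. Since $(1-e^{-\varepsilon})u\ge4\zeta$,
$$\mathcal M'(x)(y)\le e^\varepsilon\big(\mathcal M'(x')(y)-(1-e^{-\varepsilon})u+2\zeta\big)\le e^\varepsilon\big(\mathcal M'(x')(y)-2\zeta\big).$$
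Probabilities are at most one, so the right side is at most $e^{\varepsilon-2\zeta}\mathcal M'(x')(y)$.

The mechanism $\mathcal M'$ is sampled exactly by a function $G'(x,R')$ that is invariant under permutations of $x$. Each user draws a uniform string $R_i$, and we set
$$f\big((x_1,R_1),\dots,(x_n,R_n)\big)=G'(x,R_1\oplus\dots\oplus R_n).$$
This function is invariant under permutations of the users. Sorting and parity are computable in logarithmic space, so $f$ has size $\mathrm{poly}(n,S,\log(2/\beta))$.

By Theorem 4.5 and Corollary 3.2, $f$ has an anonymous shuffle $(\zeta,\beta/2)$-encoding of the stated cost. Let $S_y$ be its reference laws, and let $V_x$ be the law of its view on data $x$. Averaging over the strings $R_i$ gives, for adjacent $x,x'$,
$$V_x\ \approx_\zeta\ \sum_y\mathcal M'(x)(y)\,S_y\ \approx_{\varepsilon-2\zeta}\ \sum_y\mathcal M'(x')(y)\,S_y\ \approx_\zeta\ V_{x'}.$$
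Hence $V_x\approx_\varepsilon V_{x'}$. The distance between the decoded output and $\mathcal M(x)$ is at most $\beta/2+\beta'+2^\ell\zeta\le\beta$.

For the last statement, omit the sorting and use Theorem 4.2 in place of Theorem 4.5. ∎

### 5.2 Selection by Report-noisy-max

In the *selection* problem, each user holds a vector in $\{0,1\}^d$. The goal is to find a coordinate whose total is nearly maximal.

**Corollary 5.2.** *For $\varepsilon\le1$ and $\beta\le1/2$, there is an anonymous, $\varepsilon$-differentially private shuffle protocol for selection, of cost $\mathrm{poly}(n,d,1/\varepsilon,1/\beta)$. With probability $1-\beta$, it returns a coordinate whose total is within $O(\log(d/\beta)/\varepsilon)$ of the maximum.*

*Proof.* Add independent noise to each total, taking the integer $t$ with probability proportional to $e^{-\varepsilon|t|/2}$, and return the index of the largest result. This is Report-noisy-max, which is $\varepsilon$-differentially private (Hsu, 2017, Section 4.7). By a union bound, it has the stated accuracy except with probability $\beta/2$.

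Apply Theorem 5.1 with error $\beta/2$. Here $\ell=\lceil\log_2d\rceil$, so $1/\zeta$ is polynomial in the parameters. Each noise variable can be sampled within total variation distance $\zeta/d$ from a lookup table of polynomial size. The largest noisy total can then be found in logarithmic space. So there is a $\zeta$-sampler of polynomial size. ∎

Thus error $\alpha n$ is achievable with $n=O(\log(d/\beta)/(\alpha\varepsilon))$ users. Estimating all $d$ totals under pure privacy, as summation protocols would, requires a number of users at least linear in $d$.

### 5.3 Both errors are necessary

The following is a quantitative form of the Fourier obstruction of Halevi et al. (2023). It also explains why mixing in a uniform transcript cannot replace Lemma 2.2.

**Proposition 5.3.** *Consider a two-user additive protocol, over any finite abelian group $\Gamma$, for equality on $\{1,2,3\}$.*

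1. *If it is a $(0,\gamma)$-encoding, then $\gamma\ge1/2$.*
2. *If it is an $(\eta,0)$-encoding, then $e^\eta\ge7/6$.*
3. *If it has decoding error at most $1/4$, and views with equal outputs are within total variation distance $\delta$, then $\delta\ge1/(17|\Gamma|)$.*

*Proof.* Let $E=P_{11}$, $D=P_{12}$, and $\rho^2=\|E\|_2^2+\|D\|_2^2$. Let $\Delta$ be the largest $\ell_2$ distance between two view laws with the same output.

The Fourier transform of $P_{uv}$ is a function of $u$ times a function of $v$. Hence $\hat E\hat P_{22}=\hat D\hat P_{21}$ and $\hat E\hat P_{32}=\hat D\hat P_{31}$. By Cauchy–Schwarz and Parseval, both $\hat E^2-\hat D^2$ and $\hat E\hat D-\hat D^2$ have mean absolute value at most $2\Delta\rho$. Since
$$(\hat E-\hat D)^2=(\hat E^2-\hat D^2)-2(\hat E\hat D-\hat D^2),$$
we obtain $\|E-D\|_2^2\le6\Delta\rho$.

In the first case $\Delta=0$, so $E=D$. In the second, $E$ and $D$ have disjoint supports, so $\|E-D\|_2^2=\rho^2$, while $\Delta\le(e^\eta-1)\rho$. In the third, $\|E-D\|_1\ge1$ gives $\|E-D\|_2^2\ge1/|\Gamma|$, while $\Delta\le2\delta$ and $\rho\le\sqrt2$. ∎

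## 6 Discussion

We close by comparing with earlier constructions and noting what remains open.

### 6.1 Related work

**Secure computation by shuffling.** Ishai et al. (2006) showed how to add with statistical security using anonymous messages. Beimel et al. (2020) computed general functions with two rounds of shuffling. Halevi et al. (2023) introduced additive randomized encodings and constructed them for all functions under computational assumptions. The reduction by garbling to a two-party function, used in Section 4.1, follows their work.

The closest result is that of Bitansky et al. (2025), who gave statistically secure additive encodings for all functions. We follow their plan of first building a leaky encoding and then amplifying it, though our proofs do not use their theorem. Their privacy error is additive, and so yields approximate differential privacy. Theorem 4.2 makes the error multiplicative on every transcript, at a cost that is still polylogarithmic in the errors.

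**Pure privacy.** Ghazi et al. (2020) gave the first accurate pure shuffle protocols for summation, and Ghazi et al. (2024) brought their error close to the optimum. Cheu and Yan (2021) studied pure privacy with other intermediaries. Letting users occasionally ignore their inputs, in order to control extreme counts, is an idea from these summation protocols, and Theorem 3.1 is close to them in spirit. Removing $\delta$ by mixing in a fixed distribution is folklore. The separation into a short header and an exchangeable body is what lets these ideas reach nonlinear functions.

**Other ingredients.** Pointwise equality is due to Barthe et al. (2016), and we use the coupling framework of Hsu (2017). The table in Theorem 3.4 is a variant of the one-time truth tables of Ishai et al. (2013). The random slots in Lemma 3.3 act as a privacy blanket in the sense of Balle et al. (2019). The splitting of a product is the usual multiplication of additive shares, as in Ishai et al. (2003). Analyses of amplification by shuffling, such as Feldman et al. (2023) and Takagi and Liew (2026), concern one message per user, where pure privacy is not amplified.

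### 6.2 Further directions

Theorem 5.1 determines the accuracy achievable by pure shuffle protocols with honest users, but it does not determine their communication. Our protocols are polynomial only for mechanisms with small branching programs, and the polynomials are large. It would be useful to know how few messages suffice for pure private selection. The anonymous protocol also has cost polynomial in $1/\beta$, because it reserves space for every possible name. We do not know whether this can be made polylogarithmic.
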